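\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\cU}{\mathcal U}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\tV}{\widetilde V}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\jy}{\langle y\rangle}
\newcommand{\step}[1]{\subsection*{#1}}

\begin{document}
\title[The regularity threshold for log-log blowup]{The regularity threshold for the stability of log-log blowup for the mass critical nonlinear Schr\"odinger equation}
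\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how rough a perturbation the log-log blowup of the focusing cubic Schr\"odinger equation on $\R^2$ can withstand. In the Sobolev space with Fourier weight $(\log\log|\xi|)^\sigma$, the blowup is stable if $\sigma>2/3$. If $\sigma<2/3$, arbitrarily small Schwartz perturbations turn it into a scattering solution. In particular, log-log blowup is unstable in $L^2$. It is nevertheless stable, with high probability, under the Wiener randomization of an arbitrary $L^2$ function.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Main results and background}
This article concerns the equation
\begin{equation}\label{nls}
iu_t+\Delta u=-|u|^2u,\qquad u(0)=u_0\in L^2(\R^2).
\end{equation}
Its flow conserves the mass $\|u\|_2^2$. It is invariant under translations, phase rotations, Galilean boosts and the scaling $u\mapsto\la^{-1}u(t/\la^2,x/\la)$, all of which preserve the mass. The problem is locally well posed in $L^2$, and a solution ceases to exist only when its $L^4_{t,x}$ norm diverges \cite{CW}.

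Let $Q$ be the positive radial decaying solution of $\Delta Q-Q+Q^3=0$. Solutions with less mass than $Q$ scatter \cite{Do}. Slightly above this mass one finds the following behavior.

\begin{definition}
A solution which blows up at $T<\infty$ follows the \emph{log-log dynamics} if there are $u^*\in L^2$ and parameters $\la(t)\to0$, $\gamma(t)$ and $z(t)\to z(T)$ such that, as $t\to T$,
\begin{gather}
u(t)-\frac{e^{i\gamma(t)}}{\la(t)}Q\Big(\frac{\cdot-z(t)}{\la(t)}\Big)\to u^*\quad\text{in }L^2,\label{profile}\\
\|u\|^4_{L^4([0,t]\times\R^2)}=(1+o(1))\frac{\|Q\|_2^2}{\pi}\,|\log(T-t)|\,\log|\log(T-t)|,\label{intlaw}
\end{gather}
and if, outside a set of times of density zero for the measure $dt/(T-t)$,
\begin{equation}\label{law}
\la(t)\sqrt{\frac{\log|\log(T-t)|}{T-t}}\to\sqrt{2\pi}.
\end{equation}
It obeys the \emph{pointwise law} if \eqref{law} holds without an exceptional set.
\end{definition}

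A \emph{log-log datum} is a function $u_0\in H^1$ with $\|Q\|_2^2<\|u_0\|_2^2<\|Q\|_2^2+\alpha^*$ whose solution satisfies \eqref{profile} and the pointwise law. Here $\alpha^*$ is a small universal constant. By the work of Merle and Rapha\"el \cite{MR1,MR2,MR3,MR4,MR5,Ra}, log-log data form an open subset of $H^1$ which contains all data of negative energy in this mass range.

Colliander and Rapha\"el \cite{CR} proved stability in $H^s$ for every $s>0$. Fan and Mendelson \cite{FM} reached $L^2$ regularity for a class of random perturbations. They record the question of stability in $L^2$ as open, and suggest that the answer is negative. We answer this question and locate the threshold. Set
\[
\|f\|_{\cH^\sigma}=\big\|(\log\log(e^e+|\xi|))^\sigma\hat f\big\|_{2},\qquad
\|f\|_Z=\|e^{it\Delta}f\|_{L^8_tL^4_x(\R\times\R^2)}.
\]

\begin{thm}\label{main}
Let $u_0$ be a log-log datum.
\begin{enumerate}
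\item[(i)] Let $\sigma>2/3$. There is $\delta>0$ such that, if $\|f_1\|_{\cH^\sigma}+\|f_2\|_2+\|f_2\|_Z\le\delta$, the solution with data $u_0+f_1+f_2$ blows up in finite time and follows the log-log dynamics. If $\sigma>1$, or if $f_1=0$, it obeys the pointwise law.
\item[(ii)] Let $0\le\sigma<2/3$. There are Schwartz functions $f_n\to0$ in $\cH^\sigma$ such that the solutions with data $u_0+f_n$ exist for all $t\ge0$ and scatter.
\end{enumerate}
\end{thm}

The space $Z$ accommodates random data. Fix $\psi\in C_c^\infty(\R^2)$, let $P_k$ be the Fourier multiplier $\psi(\xi-k)$, and let $\mathfrak g_k$ be independent standard complex Gaussians. The Wiener randomization of $f$ is $f^\omega=\sum_{k\in\mathbb Z^2}\mathfrak g_k(\omega)P_kf$.

\begin{cor}\label{cor}
For each log-log datum $u_0$ there is $c>0$ with the following property. For every $f\in L^2$, with probability at least $1-Ce^{-c/\|f\|_2^2}$, the solution with data $u_0+f^\omega$ follows the log-log dynamics and obeys the pointwise law.
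\end{cor}

Theorem \ref{prepthm} below gives a version for concentrated data, in which $f$ need not be small.

\begin{rem}
We do not decide the endpoint $\sigma=2/3$, nor whether the exceptional set in \eqref{law} can be removed when $2/3<\sigma\le1$. Like the works cited above, we rely on the spectral property of Merle and Rapha\"el (Proposition \ref{spectral}), whose proof in two dimensions \cite{FMR} is numerically assisted.
\end{rem}

\subsection{Comparison with previous results}
\subsubsection{Log-log blowup in $H^1$ and $H^s$}
The law \eqref{law} was derived formally in \cite{LPSS}, and the variables $b,\beta$ used below come from that derivation. Perelman \cite{Pe} gave the first construction, in one dimension, through a study of the linearized flow. The theory of Merle and Rapha\"el rests instead on virial estimates and conservation of energy. In \cite{CR} the energy is replaced by an almost conserved one. This was extended to $d\ge3$ in \cite{SZ}, and recently to all $0<s<1$ in \cite{MMSZ}. These arguments gain a power of $\la$ from the assumption $s>0$. No such gain is available in $\cH^\sigma$, which contains every $H^s$, and we do not use the energy.

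\subsubsection{Results in $L^2$}
In \cite{FM} the function $\hat f$ has size $O(|k|^{-1})$ on the unit cube at $k$. This gives $u-e^{it\Delta}f^\omega$ some positive regularity, so that the method of \cite{CR} applies. We need no assumption on $f$, and we neither use nor prove such smoothing.

Kwak and Kwon \cite{KK} proved an averaged log-log upper bound on the blowup scale for all radial $L^2$ solutions, by a mechanism which is linear at heart. Our Lemma \ref{flux} is in a similar spirit, but is not radial and is proved by duality. To our knowledge no instability result like Theorem \ref{main}(ii) was known.

\subsection{An overview of the proof}
We write the solution as a modulated profile $P_\beta$ plus radiation $\eps$. The parameter $\beta$ measures the excess mass of the core. It drives the rate of collapse $b\approx\sqrt\beta$, which has size $1/\log\log(1/\la)$. There are three main ingredients.
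\begin{itemize}
\item A local decay estimate for the linearized flow in a collapsing frame controls $\eps$ at the level of $L^2$, with only logarithmic losses in $b$.
\item A wave of $L^2$ norm $\delta$ changes $\beta$ by $O(\delta^2)$ while it crosses the core, but the net change is only $O(\delta^3)$. The balance $\delta^3=b^2$ gives the exponent $2/3$.
\item The cubic term does not vanish. A well aimed Gaussian beam makes $\beta$ negative, and the core then disperses.
\end{itemize}
The beam is aimed with Brouwer's theorem; topological arguments were used to prescribe blowup points in \cite{PR,Fan}. The spectral step in Lemma \ref{frozen} adapts the virial argument of Merle and Rapha\"el. For related results on the spectrum of the linearized operator see \cite{Li,Kim}.

\subsection{Organization of paper}
Section \ref{s2} contains preliminaries. Section \ref{s3} describes the data and states the bootstrap lemma. Sections \ref{s4} and \ref{s5} prove the local decay and mass estimates. Section \ref{s6} proves the stability results, and Section \ref{s7} proves instability.

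\subsection{Notation}
We write $\ip fg=\int f\bar g$, $(f,g)=\Re\ip fg$, $\Lambda=1+y\cdot\nabla$, and $\eps=\eps_1+i\eps_2$ with $\eps_1,\eps_2$ real. The spaces $L^2_\pm$ have norms $\|f\|_\pm=\|\jy^{\pm4}f\|_2$. For a time interval $J$ we use the dual pair
\[
\cS(J)=L^2_sL^2_-\cap L^4_{s,y},\qquad\cN(J)=L^2_sL^2_++L^{4/3}_{s,y}.
\]
We also use the weak norm $|f|_w=\sup\{|\ip f\phi|:\|\jy^6\phi\|_{H^2}\le1\}$. Note that $|f|_w\lesssim\|f\|_-\lesssim\|f\|_4$. The mean of $\beta$ over an interval $I$ is $\beta_I$. Finally, $A\lessapprox B$ means $A\le C|\log h|^CB$, where $h$ is the small parameter introduced in Section \ref{s3}.

\section{Preliminaries}\label{s2}
\subsection{Strichartz estimates and random data}
We use the Strichartz estimates freely. We also use the standard stability theory \cite{TVZ}: if a solution has finite $L^4_{t,x}$ norm on an interval, then so do the solutions with $L^2$-close data, and they remain close in $L^\infty_tL^2_x\cap L^4_{t,x}$. Sobolev embedding gives $\|f\|_Z\lesssim\|f\|_{\dot H^{1/4}}$.

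\begin{lem}\label{random}
$\mathbb P(\|f^\omega\|_2+\|f^\omega\|_Z>R)\le Ce^{-cR^2/\|f\|_2^2}$.
\end{lem}
\begin{proof}
The pair $(8,8/3)$ is admissible, so Bernstein's inequality at unit scale gives $\|P_kf\|_Z\lesssim\|P_kf\|_2$. By the Minkowski and Khintchine inequalities, both norms of $f^\omega$ are $O(\sqrt p\,\|f\|_2)$ in $L^p_\omega$ for $p\ge8$. Now apply Chebyshev's inequality and optimize in $p$, as in \cite{BT}.
\end{proof}

\subsection{The linearized operator}
Let $L_+=-\Delta+1-3Q^2$ and $L_-=-\Delta+1-Q^2$. We recall from \cite{We,Kw} that $L_-\ge0$ with kernel spanned by $Q$, that $L_+\ge0$ on $Q^\perp$, and that $L_+$ is invertible on radial functions. Let $\rho$ be the radial solution of $L_+\rho=|y|^2Q/4$. Then
\begin{equation}\label{alg}
L_-(yQ)=-2\nabla Q,\quad L_-(|y|^2Q)=-4\Lambda Q,\quad L_+\nabla Q=0,\quad L_+\Lambda Q=-2Q,
\end{equation}
and $d_0:=(\rho,Q)=\frac18\|yQ\|_2^2>0$.

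Set $Ve=Q^2(2e+\bar e)$ and $\mathcal Ae=i(\Delta-1+V)e=L_-e_2-iL_+e_1$. The real span of $\rho,\Lambda Q,\nabla Q,i|y|^2Q,iyQ,iQ$ is invariant under $\mathcal A$, and $\mathcal A$ is nilpotent on it. The conditions
\begin{equation}\label{orth0}
e_1\perp Q,\ yQ,\ |y|^2Q,\qquad e_2\perp\Lambda Q,\ \nabla Q,\ \rho
\end{equation}
define an invariant complement. Let $\Pi_0$ be the projection onto the span along this complement. It commutes with $\mathcal A$. We put $\tV=V+i\Pi_0$.

\begin{prop}[Spectral property, \cite{MR1,FMR}]\label{spectral}
If $e\in H^1$, $e_1\perp Q,\Lambda Q,yQ$ and $e_2\perp\Lambda Q,\Lambda^2Q,\nabla Q$, then
\[
H(e):=\int|\nabla e|^2+Q\,(y\cdot\nabla Q)(3e_1^2+e_2^2)\gtrsim\int|\nabla e|^2+|e|^2e^{-|y|}.
\]
\end{prop}
By approximation, using a logarithmic cutoff for constants, the same holds when $e$ is a constant plus $O(\jy^{-1})$ and $\nabla e=O(\jy^{-2})$.

\subsection{Elliptic objects}
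We need profiles for both signs of $\beta$.

\begin{lem}\label{prof}
For small $|\beta|$ there are real radial functions $P_\beta$, of class $C^1$ in $\beta$, such that $|P_\beta|\lesssim e^{-3|y|/4}$ and, for $|\alpha|\le3$,
\[
|\partial_y^\alpha(P_\beta-Q)|\lesssim|\beta|e^{-|y|/2},\qquad|\partial^\alpha_y(\partial_\beta P_\beta-\rho)|\lesssim|\beta|^{3/4}e^{-|y|/2}.
\]
The error $\Psi=\Delta P_\beta-P_\beta+\frac\beta4|y|^2P_\beta+P_\beta^3$ satisfies
\[
\|\Psi\|_+\le\Theta(\beta):=\exp\Big(-(1-|\beta|^{1/200})\frac{\pi}{2\sqrt{|\beta|}}\Big).
\]
\end{lem}
\begin{proof}
Put $r=|y|$, $x=\sqrt{|\beta|}\,r/2$ and $\eta=|\beta|^{1/100}$. Let $a_\beta=\frac\beta4r^2\chi((1-x)/\eta)$, where $\chi$ increases smoothly from $0$ to $1$ on $[1,2]$, and let $A_\beta=-\Delta+1-a_\beta$. Define $\phi(r)=\int_0^rk$, with $k=\sqrt{1-x^2}$ for $x\le1-\eta$ and $k=1$ beyond. Then
\[
\eta\le k^2\le1-|a_\beta|,\qquad k'\ge-C\sqrt{|\beta|/\eta},\qquad\tfrac\pi4r\le\phi\le r.
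\]
For $\frac12\le\kappa\le1-\eta$ it follows that
\[
A_\beta e^{-\kappa\phi}\ge\big((1-\kappa^2)k^2+\kappa k'\big)e^{-\kappa\phi}\gtrsim\eta^2e^{-\kappa\phi}.
\]
By the maximum principle, $A_\beta^{-1}$ has norm $O(\eta^{-2})$ on $e^{-\kappa\phi}L^\infty$.

We have $|a_\beta|\le|\beta|r^2$ and $|\partial_\beta a_\beta|\lesssim r^2/\eta$, and $\partial_\beta a_\beta=r^2/4$ for $x\le\frac12$. Use the resolvent identity, with a few values $\kappa\in(0.96,1)$ to absorb powers of $r$. It shows that, as operators from $e^{-2r}L^\infty$ to $e^{-3r/4}L^\infty$,
\[
A_\beta^{-1}=A_0^{-1}+O(|\beta|^{9/10}),\qquad\partial_\beta A_\beta^{-1}=A_0^{-1}\tfrac{r^2}4A_0^{-1}+O(|\beta|^{9/10}).
\]
We solve $P=A_\beta^{-1}P^3$ near $Q$, among radial functions in $e^{-3r/4}L^\infty$, by the implicit function theorem. The linearization at $\beta=0$ is the invertible operator $A_0^{-1}L_+$. This gives $\partial_\beta P_\beta=\rho+O(|\beta|^{9/10})$ in that space, and elliptic regularity gives the bounds on derivatives.

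Finally, $|P_\beta|\lesssim\eta^{-2}e^{-(1-\eta)\phi}$. The function $\Psi=(\frac\beta4r^2-a_\beta)P_\beta$ is supported in $x\ge1-2\eta$, where $\phi\ge(1-C\eta)\pi/(2\sqrt{|\beta|})$.
\end{proof}

\subsection{Frames}
For $g=(\la,z,\gamma,b,\nu)\in\R_+\times\R^2\times\R\times\R\times\R^2$, define the unitary map
\[
(gv)(x)=\la^{-1}e^{i\gamma-ib|y|^2/4+i\nu\cdot y/2}v(y),\qquad y=(x-z)/\la.
\]
A \emph{frame} is an absolutely continuous path $g(s)$ together with a continuous function $\beta(s)$. Physical time is given by $dt=\la^2ds$. A direct computation gives $\la^2(i\partial_t+\Delta)(gv)=g\mathcal Dv$, where
\[
\mathcal D=i\partial_s+\Delta-1+\tfrac\beta4|y|^2+\cM,\qquad\cM=-im_1\Lambda-im_2\cdot\nabla+\tfrac{m_3}4|y|^2+\tfrac12m_4\cdot y+m_5,
\]
and $m=(m_1,\dots,m_5)$ is defined by
\begin{equation}\label{m}
\begin{gathered}
\la_s/\la=-b+m_1,\qquad z_s/\la=\nu+m_2,\qquad b_s=\beta-b^2+2bm_1+m_3,\\
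(\nu/\la)_s=-(bm_2+m_4)/\la,\qquad\gamma_s=1+\tfrac14|\nu|^2+\tfrac12m_2\cdot\nu-m_5.
\end{gathered}
\end{equation}
The propagator of $\mathcal D$ is $\cU(s,s')=g(s)^{-1}e^{i(t-t')\Delta}g(s')$. Since $\cM$ is symmetric, Schwartz solutions of $\mathcal Dv=0$ are determined by their data. Hence $\cU$ depends only on $(\beta,m)$. On an interval $J$ we set
\[
\cG G(s)=i\int_{s'\in J,\ s'<s}\cU(s,s')G(s')\,ds'.
\]
The $L^4$ norm in space and time is the same in the variables $(s,y)$ and $(t,x)$.

We call a frame \emph{$\mu$-regular} on $J$ if, for a fixed constant $C_0$,
\[
|b|+|\nu|\le C_0\mu,\qquad\int_I|m|\le\mu\ \text{ for }|I|\le\mu^{-1},\qquad\la(s)\le C_0e^{-\mu(s-s')/C_0}\la(s')\ \text{ for }s'\le s.
\]

\section{Preparation of initial data and setting up the bootstrap}\label{s3}
\subsection{Description of initial data}
\begin{definition}
A function is \emph{prepared} if it equals $g_0P_{b_0^2}+r$, where $g_0=(\la_0,z_0,\gamma_0,b_0,0)$, $b_0>0$, $r\in L^2$ and $\la_0^{1/4}\|r\|_Z\le b_0^{10}$.
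\end{definition}

Besides Proposition \ref{spectral}, we take one fact from the $H^1$ theory; see \cite{MR4} and \cite[Section 2.2]{CR}. If $U$ is the solution issued from a log-log datum, there are times $t_0$ with $b_0>0$ and $\la_0$ arbitrarily small such that
\begin{equation}\label{MRdata}
U(t_0)=\frac{e^{i\gamma_0}}{\la_0}(\widetilde Q_{b_0}+\eps_0)\Big(\frac{\cdot-z_0}{\la_0}\Big),\qquad\|\eps_0\|_2\le1,\quad\|\nabla\eps_0\|_2\le e^{-c/b_0}.
\end{equation}
Here $e^{ib|y|^2/4}\widetilde Q_b$ is real and radial, tends to $Q$ in $e^{-c|y|}C^2$ as $b\to0$, and solves the equation of Lemma \ref{prof} for $\beta=b^2$ with an error $O(e^{-c/b})$ in $L^2$.

The difference $D=e^{ib|y|^2/4}\widetilde Q_b-P_{b^2}$ therefore satisfies
\[
\|L_+D\|_2\le o(1)\|D\|_2+O(e^{-c/\sqrt b}),
\]
where we split the term $b^2|y|^2D$ at $|y|=b^{-1/2}$. So $\|D\|_2\lesssim e^{-c/\sqrt b}$. By interpolation and $\dot H^{1/4}\subset Z$, every function of the form \eqref{MRdata} with $b_0$ small is prepared, with $\la_0^{1/4}\|r\|_Z\le b_0^{11}$.

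\begin{thm}\label{prepthm}
There is $b^*>0$ such that every prepared datum with $b_0\le b^*$ generates a solution which follows the log-log dynamics and obeys the pointwise law. In particular, let $a_0$ have the form \eqref{MRdata} with $b_0\le b^*$, and let $f\in L^2$. Then this conclusion holds for $a_0+f^\omega$ with probability at least
\[
1-C\exp\big(-c\,b_0^{20}\la_0^{-1/2}\|f\|_2^{-2}\big).
\]
\end{thm}
The data $a_0$ of \cite{FM} have this form, with $\la_0$ doubly exponentially small in $1/b_0$.

\subsection{Modulation}
We write $u=g(P+\eps)$ with $P=P_\beta$, and impose
\begin{equation}\label{orth}
\eps_1\perp P,\ yQ,\ |y|^2Q,\qquad\eps_2\perp\Lambda Q,\ \nabla Q,\ \rho.
\end{equation}
When $|\beta|+|\eps|_w$ is small, the Jacobian of these conditions with respect to $(g,\beta)$ is invertible, because \eqref{orth0} defines a complement. By the implicit function theorem, such a decomposition continues uniquely, is absolutely continuous in time, and depends continuously on the data. It can be continued as long as $|\beta|+|\eps|_w$ stays small and $g$ and $\|u\|_{L^4_{t,x}}$ stay finite.

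The equation for $\eps$ is $\mathcal D\eps=-G$, where $G=V\eps+F+\Psi+|\eps|^2\eps$ and
\[
F=(P^2-Q^2)(2\eps+\bar\eps)+P(2|\eps|^2+\eps^2)+i\beta_s\partial_\beta P+\cM P.
\]
The wave emitted during an interval $J$ is
\[
\cE(J)=i\int_Je^{-it\Delta}gG\,ds.
\]
It is the increment of $e^{-it\Delta}g\eps$ over $J$. By \eqref{orth}, the quantity $\|P_\beta\|_2^2+\|\eps\|_2^2$ is constant.

\begin{lem}\label{mod}
Suppose that $|\beta|+|\eps|_w$ is small on $J$. Put $q=\|\eps\|_-^2+\|\eps\|_-\|\eps\|_4^2$. Then
\begin{gather}
|m|+|\beta_s|\lesssim|\beta|\|\eps\|_-+q+\Theta(\beta),\label{modpt}\\
d_0\beta_s=-\Im\int(Q^2\eps^2+Q|\eps|^2\eps)+O\big((|\beta|^{3/4}+|\eps|_w)q+\Theta(\beta)\|\eps\|_-\big).\label{betas}
\end{gather}
Let $X=\|\eps\|_{\cS(J)}$, $Y=\|\eps\|_{L^2(J;L^2_-)}$, $\bar\Theta=\|\Theta(\beta)\|_{L^2(J)}$ and $\beta^*=\sup_J|\beta|$. If $X,\bar\Theta\le1$, then
\begin{gather}
\|G-\tV\eps\|_{\cN(J)}\lesssim\beta^*Y+X^2+\bar\Theta,\label{Gest}\\
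\int_J|m|\lesssim|J|^{1/2}(\beta^*Y+\bar\Theta)+X^2,\qquad\int_J|\beta_s|\lesssim X^2+X\bar\Theta.\label{mint}
\end{gather}
Moreover $|\eps|_w$ varies by $O(Y+X^2+\bar\Theta)$ on unit intervals, and has this size if $|J|\ge1$.
\end{lem}
\begin{proof}
Differentiate \eqref{orth}. By \eqref{alg}, and because $\|\Pi_0\eps\|_+\lesssim|\beta|\|\eps\|_-$, the terms linear in $\eps$ are $O(|\beta|\|\eps\|_-)$. The nonlinear terms are $O(q)$, and $\cM\eps$ contributes $O(|m||\eps|_w)$. The coefficient matrix of $(m,\beta_s)$ is a small perturbation of an invertible one. This proves \eqref{modpt}.

Computed exactly, the derivative of the condition $(\eps_1,P)=0$ is
\[
\beta_s(P-\eps_1,\partial_\beta P)=-\Im\int(P^2\eps^2+P|\eps|^2\eps+\Psi\eps)-\Im\ip\eps{\cM P}.
\]
Together with \eqref{modpt} and Lemma \ref{prof}, this gives \eqref{betas}.

Next, $\int q\le Y^2+YX^2$ and $q\lesssim\|\eps\|_4^2+\|\eps\|_4^3$. The last two terms have norms $O(X^2)$ in $L^2_s$ and $O(X^3)$ in $L^{4/3}_s$, respectively. This gives \eqref{Gest} and \eqref{mint}, and also
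\begin{equation}\label{meps}
\int_J|m|\|\eps\|_-\lesssim\beta^*Y^2+X^3+Y\bar\Theta.
\end{equation}
For $\phi$ as in the definition of $|\cdot|_w$, we have $|\partial_s\ip\eps\phi|\lesssim(1+|m|)\|\eps\|_-+|\ip G\phi|$. The last assertion follows.
\end{proof}

\subsection{Bootstrap set-up}
Let $h(s)=1/\log s$. We start at a large time $s_0$, set $h_j=h(s_j)$ and $s_{j+1}=s_j+h_j^{-3}$, and consider a decomposition on $[s_0,s^*]$. The \emph{windows} are $J_j=[s_j,s_{j+1}]\cap[s_0,s^*]$, and a window is \emph{complete} if $s_{j+1}\le s^*$. Put
\[
X_j=\|\eps\|_{\cS(J_j)},\qquad W_j=\|\cU(s,s_0)\eps(s_0)\|_{\cS(J_j)},\qquad\Theta_j=\|\Theta(\beta)\|_{L^2(J_j)}.
\]
In the rest of this section and in Sections \ref{s5} and \ref{s6}, $o(1)$ refers to $s\to\infty$ and is uniform in the solution. We assume that initially
\begin{equation}\label{init}
b(s_0)=\pi h_0,\qquad|\beta(s_0)-b(s_0)^2|+|\nu(s_0)|+|\eps(s_0)|_w\le h_0^3.
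\end{equation}
The bootstrap assumptions are
\begin{equation}\label{B}
\begin{gathered}
h\le b\le h^{1/2},\qquad|\beta|,|\nu|\le h,\qquad|\eps|_w\le h^{1/2},\qquad X_j\le h_j^{2/3},\\
b(s)\le2b(s')\quad\text{whenever $s,s'$ lie in five consecutive windows.}
\end{gathered}
\end{equation}
The data enter through the following condition.
\begin{itemize}
\item[$(H_\sigma)$] We have $W_j\le h_0^{3/2}$ for $j\le10$. For each $j$ there is a splitting $\eps(s_0)=e^\sharp+e^\flat$ with
\[
\|e^\sharp\|_2+\sum_{k\ge j}\|\cU(s,s_0)e^\flat\|_{\cS(J_k)}\le h_j^\sigma.
\]
\end{itemize}

\begin{lem}[Bootstrap lemma]\label{boot}
Let $2/3<\sigma\le3/2$, and let $s_0$ be large depending on $\sigma$. Assume \eqref{init}, \eqref{B} and $(H_\sigma)$. Then on $[s_0,s^*]$
\[
2h\le b\le(\pi+o(1))h+C|\log h|^Ch^\sigma,\qquad|\beta|+|\nu|\lesssim h^{7/6},\qquad|\eps|_w+X_j\lessapprox h^\sigma,
\]
and $b$ varies by $o(h)$ on any five consecutive windows.
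\end{lem}

We record some consequences of \eqref{B} alone. We have $\Theta_j\le h_j^{100}$, and \eqref{mint} gives $\int_I|m|\lesssim h^{7/6}$ for $|I|\le1/h$. Hence, for $s'\le s$,
\begin{equation}\label{lam}
\log\frac{\la(s')}{\la(s)}=(1+o(1))\int_{s'}^sb+o(1),\qquad\la(s)\int_{s_0}^s\frac{|m|}\la\lesssim h(s)^{7/6}.
\end{equation}
So the frame is $b(s_j)$-regular on $J_j$ and its neighbors. Across half of a complete window, $\la$ decreases by a factor $s^{-c\log s}$, which beats every power of $s$.

The window $J_j$ corresponds to a physical time interval $I_j$ of length $O(\la(s_j)^2/h_j)$. By H\"older's inequality, every $v$ satisfies
\begin{equation}\label{Zest}
\|g^{-1}v\|_{\cS(J_j)}\lesssim h_j^{-1}\la(s_j)^{1/4}\|v\|_{L^8(I_j;L^4)}.
\end{equation}

\section{Local decay estimates}\label{s4}
\begin{lem}\label{free}
If the frame is $\mu$-regular on $J$ and $\mu$ is small, then
\[
\|\cU(s,s')e\|_{\cS(J)}\lesssim|\log\mu|\,\|e\|_2,\qquad\|\cG G\|_{\cS(J)\cap L^\infty L^2}\lesssim|\log\mu|\,\|G\|_{\cN(J)}.
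\]
\end{lem}
\begin{proof}
Let $\tau=s-s'$, and let primes denote values at $s'$. The kernel of $i\cU(s,s')$ is $e^{i\varphi}/(4\pi B)$, where
\[
B=\frac{t-t'}{\la\la'},\qquad\varphi=\frac{|z-z'+\la y-\la'y'|^2}{4(t-t')}-\gamma+\gamma'+O\big(\mu\jy^2\langle y'\rangle^2\big).
\]
For $\tau\ge1$, regularity and \eqref{m} give
\begin{gather*}
|\log(\la/\la')|\lesssim\mu\tau,\qquad t-t'\sim\la'^2\min(\tau,\mu^{-1}),\\
|z-z'|\lesssim\la'\min(\mu\tau,1),\qquad|\gamma-\gamma'-\tau|\lesssim\mu+\mu^2\tau.
\end{gather*}
Therefore
\begin{equation}\label{kernel}
B^{-1}\lesssim\tau^{-1}e^{-c\mu\tau},\qquad|\varphi+\tau|\lesssim(\tau^{-1}+\mu+\mu^2\tau)\jy^2\langle y'\rangle^2.
\end{equation}
With unitarity, this gives $\|\cU(s,s')\|_{L^2_+\to L^2_-}\lesssim\langle\tau\rangle^{-1}e^{-c\mu\tau}$. Schur's test bounds $\cG$ from $L^2L^2_+$ to $L^2L^2_-$, and a $TT^*$ argument gives the homogeneous local estimate. The $L^4$ estimates are those of Strichartz. The mixed estimates follow from the Christ--Kiselev lemma \cite{CK}.
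\end{proof}

We compare $\cG$ with the convolution operator $\cG_\mu c(s)=i\int_0^\infty e^{-\mu\tau}e^{i\tau(\Delta-1)}c(s-\tau)\,d\tau$. We say that $e^{-i\omega s}$ has frequency $\omega$.

\begin{lem}\label{frozen}
The operator $1-\cG_\mu\tV$ has a causal inverse on $L^2(\R;L^2_-)$, bounded uniformly in $\mu>0$. If $\mu$ is small and $e=(1-\cG_\mu\tV)^{-1}f$, then the part of $\int\tV e\,dy$ with frequencies $|\omega-1|\le\mu^{1/4}$ has $L^2_s$ norm $O(\|f\|_{L^2L^2_-}/|\log\mu|)$.
\end{lem}
\begin{proof}
Treat $e$ and $\bar e$ as independent unknowns and take the Fourier transform in $s$. The operator becomes $1-R(\zeta)\mathbf V$ on $(L^2_-)^2$. Here $\zeta=\omega+i\mu$, the operator $\mathbf V$ is the complex linear extension of $\tV$, and
\[
R(\zeta)=\operatorname{diag}\big((-\Delta+1-\zeta)^{-1},\,(-\Delta+1+\zeta)^{-1}\big).
\]
This is the identity plus a compact operator, holomorphic in $\Im\zeta>0$. By the Paley--Wiener theorem, the first claim follows if it is bounded below uniformly in $\Im\zeta>0$.

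For $\Re k\ge0$, the kernel of $(-\Delta+k^2)^{-1}$ is $\frac1{2\pi}K_0(k|y-y'|)$. As a Hilbert--Schmidt operator from $L^2_+$ to $L^2_-$, it is continuous for $k\ne0$ and tends to zero as $k\to\infty$. As $k\to0$, it equals $-\frac1{2\pi}(\log|y-y'|+\log k+c_0)+o(1)$. Because of the term $\log k$, the second claim follows from the uniform bound.

Suppose that the uniform bound fails along a sequence $\zeta_n$. By symmetry we may take $\Re\zeta_n\ge0$. The sequence is bounded. By compactness we obtain a limit $\zeta$ and a nonzero solution $\mathbf U=(U,U')\in(L^2_-)^2$ of
\[
-i\zeta\mathbf U=(\mathcal A-\Pi_0)\mathbf U.
\]
Apply $\Pi_0$. Since $\mathcal A\Pi_0$ is nilpotent and $1-i\zeta\ne0$, we get $\Pi_0\mathbf U=0$. Thus $\phi_1=U+U'$ and $\phi_2=U-U'$ satisfy the orthogonality conditions \eqref{orth0}, and
\[
L_+\phi_1=\zeta\phi_2,\qquad L_-\phi_2=\zeta\phi_1.
\]
Put $c=Q^2(2U+U')$. The function $U'=(-\Delta+1+\zeta)^{-1}Q^2(2U'+U)$ is Schwartz, and so is $U$ if $\zeta\notin[1,\infty)$.

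If $\zeta>1$, then $U$ is the outgoing resolvent of $c$. The equation for $U'$ gives $\Im\int Q^2U'\bar U=0$, so $\Im\ip Uc=0$. Hence $\hat c$ vanishes on the circle $|\xi|^2=\zeta-1$, and again $U$ is Schwartz. If $\zeta=1$, the term $\log k$ forces $\int c=0$. Then $U$ is a constant plus $O(\jy^{-1})$, and $\nabla U=O(\jy^{-2})$.

Suppose first that $\zeta$ is not real. Then $\phi_2\ne0$. As $\phi_2\perp\rho$ and $\phi_1\perp Q$, we have
\[
\zeta\ip{\phi_1}{\phi_2}=\ip{L_-\phi_2}{\phi_2}>0,\qquad\zeta\ip{\phi_2}{\phi_1}=\ip{L_+\phi_1}{\phi_1}\ge0.
\]
This gives $\zeta^2\ge0$, a contradiction.

So $\zeta$ is real, and we may take $\phi_1,\phi_2$ real. Choose $e_1=\phi_1+c_1\Lambda Q$ orthogonal to $\Lambda Q$, and $e_2=\phi_2+c_2Q$ orthogonal to $\Lambda^2Q$. Then $e=e_1+ie_2$ satisfies the conditions of Proposition \ref{spectral}, and
\[
L_+e_1=\zeta e_2-(\zeta c_2+2c_1)Q,\qquad L_-e_2=\zeta e_1-\zeta c_1\Lambda Q.
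\]
Pair these equations with $\Lambda e_1$ and $\Lambda e_2$, and add. The result is $H(e)=0$. This is legitimate also for $\zeta=1$: the constant coefficient terms of order zero combine into $(e_1-e_2)\Lambda(e_1-e_2)$, where $e_1-e_2$ is Schwartz, and the boundary terms on $|y|=R$ are $O(1/R)$. Hence $e=0$. Since $\phi_1\perp|y|^2Q$ and $\phi_2\perp\rho$, we get $c_1=c_2=0$. So $\mathbf U=0$, a contradiction.
\end{proof}

\begin{prop}\label{decay}
If the frame is $\mu$-regular on $J$ and $\mu$ is small, then
\[
\|e\|_{L^2(J;L^2_-)}\lesssim\|e-\cG\tV e\|_{L^2(J;L^2_-)}\qquad\text{for all }e\in L^2(J;L^2_-).
\]
\end{prop}
\begin{proof}
Here $o(1)$ refers to $\mu\to0$. For scalar functions $\mathfrak c$ on $J$, define
\[
\mathcal K\mathfrak c(s)=\int e^{-i\tau}k(s,s')\mathfrak c(s')\,ds',\qquad k(s,s')=\frac{\mathbf 1_{\tau\ge1}}{4\pi}\Big(\frac1B-\frac{e^{-\mu\tau}}\tau\Big).
\]
Since $B=\tau(1+O(\mu\tau))$ for $1\le\tau\le\mu^{-1}$, the bound \eqref{kernel} gives $|k|\lesssim\mu e^{-c\mu\tau}$. So $\mathcal K$ is bounded on $L^2$.

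We claim that the operator $c\mapsto(\cG-\cG_\mu)c-\mathcal K(\int c\,dy)$ has norm $o(1)$ from $L^2L^2_+$ to $L^2L^2_-$. Fix a large $R$. The range $\tau\le1/R$ contributes $O(1/R)$ by unitarity. The range $1/R\le\tau\le R$ contributes $o(1)$, because there the kernels converge. The range $\tau\ge R$ contributes $O(1/R+\mu|\log\mu|)$ by \eqref{kernel}. This proves the claim.

Let $A\mathfrak c(s)=\mu^{1/2}\int_0^{\mu^{-1/2}}e^{-ir}\mathfrak c(s-r)\,dr$. For $0\le r\le\mu^{-1/2}$ and $\tau\ge\mu^{-3/4}$, replacing $s'$ by $s'+r$ changes $\la'$ and $t-t'$ by factors $1+O(\mu^{1/4})$. Thus
\[
|k(s,s'+r)-k(s,s')|\lesssim\mu^{1/4}\tau^{-1}e^{-c\mu\tau}.
\]
For smaller $\tau$ we use $|k|\lesssim\mu$. Schur's test gives $\|\mathcal K-\mathcal KA\|=o(1)$. The symbol of $A$ is $O(\min(1,\mu^{1/2}/|\omega-1|))$.

Now let $f=e-\cG_\mu\tV e$ on $J$ and $f=0$ elsewhere. By causality, $(1-\cG_\mu\tV)^{-1}f$ vanishes to the left of $J$ and equals $e$ on $J$. Lemma \ref{frozen} gives $\|e\|\lesssim\|f\|$ and $\|A\int\tV e\,dy\|_{L^2(J)}=o(1)\|f\|$. Hence $\|(\cG-\cG_\mu)\tV e\|=o(1)\|f\|$, and therefore $\|f\|\le2\|e-\cG\tV e\|$.
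\end{proof}

\section{Mass estimates}\label{s5}
\subsection{Exchange of mass with the radiation}
The quadratic term in \eqref{betas} has no net effect.

\begin{lem}\label{nf}
In the setting of Lemma \ref{mod}, let $|J|\ge1$, and let $\chi$ be Lipschitz and supported in $J$, with $|\chi|\le1$. Then
\[
d_0\int\chi\beta_s=-\Im\iint\chi Q|\eps|^2\eps+O\big(\|\chi'\|_\infty Y^2+Y^{5/2}X^{1/2}+X^4+(\beta^*)^{3/4}X^2+X\bar\Theta\big).
\]
In particular, for intervals $I,I'\subset J$ with $|I|\le|I'|$,
\begin{equation}\label{means}
|\beta_I-\beta_{I'}|\lesssim X^2/|I|+X^3+(\beta^*)^{3/4}X^2+X\bar\Theta.
\end{equation}
\end{lem}
\begin{proof}
By Lemma \ref{mod}, the error in \eqref{betas} is acceptable. It remains to bound $\Im\iint\chi Q^2\eps^2$. In this proof, brackets denote pairings in space and time.

Let $\Pi$ be a Fourier multiplier in $s$ with smooth real symbol $\Pi(\omega)$, such that $\Pi(\omega)+\Pi(-\omega)=1$ and $\Pi(\omega)=0$ for $\omega\ge\frac12$. The operator $\mathcal D_0=i\partial_s+\Delta-1$ has symbol $\omega-|\xi|^2-1$, which is elliptic on the support of $\Pi$. Put
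\[
e=\mathbf 1_J\eps,\qquad c=Ve,\qquad\mathcal T=\mathcal D_0^{-1}\Pi,\qquad\phi=\mathcal Tc.
\]
For every $M$, the function $\jy^M\phi$ has norm $O(Y)$ in $L^2_sH^2\cap H^1_sL^2$, hence also in $L^\infty_sH^1$ and in $L^8_{s,y}$.

The operators $\Pi$ and $\mathcal T$ are self-adjoint. The $\omega$-derivatives of their symbols are bounded in $H^1_\omega$, uniformly in $\xi$. So their kernels in $s$, multiplied by $s$, are integrable, and their commutators with $\chi$ have norm $O(\|\chi'\|_\infty)$ on $L^2$.

We have $\mathcal D_0\eps=-c-\mathcal R$ on $J$, where $\mathcal R=F+\Psi+|\eps|^2\eps+(\frac\beta4|y|^2+\cM)\eps$. Testing against $\chi\phi$ gives
\[
\ip e{\chi\Pi c}+\ip e{i\chi'\phi}=-\ip c{\chi\mathcal Tc}-\ip{\mathcal R}{\chi\phi}.
\]
Take imaginary parts, and ignore errors $O(\|\chi'\|_\infty Y^2)$. The second and third terms disappear, and so does the part $2\ip{Qe}{\chi\Pi Qe}$ of the first. What remains of the first term is
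\[
\ip{Qe}{\chi\Pi Q\bar e}=\iint\chi\,Qe\,(1-\Pi)(Qe).
\]
The transpose of $\Pi$ is $1-\Pi$, so this equals $\frac12\iint\chi Q^2e^2$ up to an ignored error.

It remains to bound $\ip{\mathcal R}{\chi\phi}$. The linear terms containing $P^2-Q^2$ or $\beta|y|^2$ give $\beta^*Y^2$. The quadratic terms give
\[
\|\phi\|_{L^8}\big\||P|^{1/2}\eps\big\|^2_{L^{16/7}}\lesssim Y\cdot Y^{3/2}X^{1/2}.
\]
The cubic term gives $YX^3$, and $\Psi$ gives $Y\bar\Theta$. By \eqref{modpt}, the terms $\beta_s\partial_\beta P$ and $\cM P$ give $\beta^*Y^2+Y\int q+Y\bar\Theta$. Finally $|\ip{\cM\eps}{\chi\phi}|\lesssim Y\int|m|\|\eps\|_-$, which is bounded by \eqref{meps}. All these are acceptable.

For \eqref{means}, take $\chi'=\mathbf 1_I/|I|-\mathbf 1_{I'}/|I'|$.
\end{proof}

\subsection{A lower bound for the emitted mass}
Here $\psi(0)$ denotes the value of a free wave at the physical time $t=0$.

\begin{lem}\label{flux}
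Fix a small $\eta>0$, and let $S\ge s_0$ be large depending on $\eta$. Assume \eqref{B} with $s^*\ge2S$, and assume that $b$ varies by $o(h)$ on each window. Then to each complete window $J_j\subset[S,2S]$ one can attach a free wave $\psi_j$, with $\|\psi_j\|_2\le1$, such that
\begin{equation}\label{fluxlow}
|\ip{\cE(J_j)}{\psi_j(0)}|\ge e^{-(1+C\eta)\pi/(2b(s_j))}-C|\log h|^CX_j^2.
\end{equation}
For two different such windows, $|\ip{\cE(J_k)}{\psi_j(0)}|+|\ip{\psi_k}{\psi_j}|\le S^{-10}$.
\end{lem}
\begin{proof}
Let $\mu=b(s_j)$, $\mu'=(1-\eta)\mu$ and $L=(\eta\mu)^{-1/2}$. Using the symmetries, and shifting $s$, we normalize the midpoint of $J_j$ to $s=0$, $\la=1$, $z=0$, $\gamma=0$ and $t=-1/(2\mu')$.

\emph{The test wave.} For $t\in\mathbb C\setminus[0,\infty)$, put
\[
\varsigma(t)=-\frac{\log(-2\mu't)}{2\mu'},\qquad\Xi(t)=\exp\big(i\varsigma-\varsigma^2/L^2\big).
\]
In the lower half plane $|\Im\varsigma|\le\pi/(2\mu')$, so
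\[
|\Xi|\le e^{(1+C\eta)\pi/(2\mu)}e^{-(\Re\varsigma)^2/L^2}.
\]
By the Paley--Wiener theorem, $\Xi(t)=\int_0^\infty e^{-itr}A(r)\,dr$ there, with $A$ Schwartz. Define the free wave
\[
\psi(t,x)=\frac1\pi\int e^{ix\cdot\xi-it|\xi|^2}A(|\xi|^2)\,d\xi.
\]
By Plancherel's theorem,
\[
\|\psi\|_2=\sqrt2\,\|\Xi\|_{L^2(\R)}\le E_j:=e^{(1+C\eta)\pi/(2\mu)}.
\]
In the same way, $\psi(0)$ has norm at most $e^{C/\mu}\le S^C$ in $H^1\cap\langle x\rangle^{-1}L^2$. Sobolev embedding and the dispersive estimate give $\|\psi(t)\|_4\le S^C\langle t\rangle^{-1/2}$. Since $|t|\gtrsim\la^2$ for $s\le0$, we obtain
\begin{equation}\label{psiloc}
\|g(s)^{-1}\psi\|_4\le S^C\min(\la,\la^{-1})^{1/2}.
\end{equation}
We set $\psi_j=\psi/E_j$. The last assertion of the lemma follows from these bounds, H\"older's inequality, and the decay of $\la$ across half a window.

Expanding the Bessel function in the angular integral gives
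\begin{equation}\label{series}
\psi(t,x)=\sum_{n\ge0}\frac{(-|x|^2/4)^n}{n!^2}(i\partial_t)^n\Xi(t)
\end{equation}
for $\Im t<0$, and by continuity for $t<0$. For $t<0$, put $\ell=\sqrt{-2\mu't}$ and $\tilde y=|x|/\ell$, and suppose that $\mu'\tilde y\le0.9$. Apply Cauchy's estimates on the disc of radius $\mu'\tilde y|t|$ about $t$. They give $|\psi|\le e^{\tilde y/2}\sup|\Xi|$. On this disc, $|\Im\varsigma|\le\arcsin(\mu'\tilde y)/(2\mu')\le\frac\pi4\tilde y$, and $\varsigma$ varies by $O(\tilde y)$. Therefore
\begin{equation}\label{psibd}
|\psi(t,x)|\le e^{-\varsigma(t)^2/(2L^2)}e^{(1/2+\pi/4+C\eta)\tilde y}.
\end{equation}

\emph{Comparison with the frame.} We have $\frac d{dt}\la^2=-2b+2m_1$ and $\frac d{dt}\ell^2=-2\mu'$. Since $\la^2>0$, it follows that on $J_j$
\[
t<0,\qquad\ell\gtrsim\sqrt\eta,\qquad\la\le(1+C\eta)\ell.
\]
Also $|z|\lesssim\max(1,\la)$, so $\tilde y\le(1+C\eta)|y|+C_\eta$. Since $\frac12+\frac\pi4<\frac43$, the bound \eqref{psibd} gives
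\begin{equation}\label{dom}
|g^{-1}\psi|\lesssim_\eta\la\,e^{-\varsigma^2/(2L^2)}e^{4|y|/3}\qquad\text{for }|y|\le0.8/\mu.
\end{equation}
For $s\le1/\mu$ we have $|\varsigma|\gtrsim|s|$ and $\la\lesssim e^{2\mu|s|}$. For $s\ge1/\mu$ we have $\varsigma\gtrsim1/\mu$ and $\la\lesssim e^{-\mu s/2}$. So the factor $\la e^{-\varsigma^2/(2L^2)}$ is $O_\eta(e^{-cs^2/L^2})$ for $s\le1/\mu$, and its integral over $s\ge1/\mu$ is $o(1)$.

Now let $s=Lr$ with $r$ bounded. Then $\gamma=s+o(1)$, and
\[
t+\frac1{2\mu'}=s-\mu s^2+o(1)=\varsigma-\mu'\varsigma^2+o(1).
\]
Thus $\varsigma=s-r^2+o(1)$. Also $\Xi(t+\tau)/\Xi(t)\to e^{i\tau}$ locally uniformly in $\tau\in\mathbb C$. By \eqref{series},
\[
g^{-1}\psi\to e^{-(1+i)r^2}I_0(|y|),
\]
where $I_0>0$ is the modified Bessel function.

\emph{Duality.} Let $v=P+\eps$. We have $\frac d{dt}\ip u\psi=i\ip{|u|^2u}\psi$. By \eqref{psiloc}, $\ip{gP}\psi=o(1)$ at both ends of $J_j$. Hence the pairing of $\cE(J_j)$ with the data of $\psi$ equals
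\[
i\int_{J_j}\ip{|v|^2v}{g^{-1}\psi}\,ds+o(1).
\]
By \eqref{dom} and dominated convergence, the term $P^3$ on $|y|\le0.8/\mu$ contributes
\[
iL\Big(\int_\R e^{-(1-i)r^2}dr\int Q^3I_0\,dy+o(1)\Big),
\]
whose modulus is at least $cL$. The terms of the form $P^2\eps$ on the same region contribute $O(L^{1/2}X_j+X_j)=o(L)$, since $P^2\lesssim e^{-3|y|/2}$.

All other terms have $\cN(J_j)$ norm $\lesssim e^{-1.7/\mu}+e^{-1.1/\mu}X_j+X_j^2\lesssim e^{-1.7/\mu}+X_j^2$. We pair them with $\psi$ using Lemma \ref{free}. Since $E_j\le e^{1.6/\mu}$, they contribute at most $o(1)+C|\log h|^CX_j^2E_j$. Dividing by $E_j$ proves \eqref{fluxlow}.
\end{proof}

\section{Proof of the bootstrap lemma and of stability}\label{s6}
\subsection{Proof of Lemma \ref{boot}}
\step{Step 1: the radiation}
The source $G$ has norm $O(1)$ in $\cN(J_k)$. By the dispersive estimate from $L^{4/3}$ to $L^4$,
\begin{equation}\label{old0}
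\|e^{it\Delta}\cE(J_k)\|_{L^8(t\ge t(s_{k+1}+1);L^4)}\lesssim h_k^{-2}\la(s_{k+1})^{-1/4}.
\end{equation}
With \eqref{Zest}, this shows that old sources are negligible:
\begin{equation}\label{old}
\|g^{-1}e^{it\Delta}\cE(J_k)\|_{\cS(J_j)}\le2^{k-j}s_j^{-20}\qquad(k\le j-2).
\end{equation}
The same holds for any source of unit norm in $\cN(J_k)$. By $TT^*$ and Lemma \ref{free}, we get $\sum_j\|\cU e\|^2_{\cS(J_j)}\lessapprox\|e\|_2^2$ over any range of windows in which $h$ changes by a bounded factor. So $(H_\sigma)$ gives $\sum_jW_j^2\lessapprox h^{2\sigma}$ over such a range.

Let $J=J_{j-2}\cup J_{j-1}\cup J_j$. Let $\chi$ vanish on $J_{j-2}$, be linear on $J_{j-1}$, and equal $1$ on $J_j$; if $j\le1$, take $\chi=1$. Duhamel's formula on $J$ gives
\[
(1-\cG\tV)(\chi\eps)=\chi\,\cU(s,s_0)\eps(s_0)+\chi\,\cG(G-\tV\eps)+[\chi,\cG]\tV\eps+O(s_j^{-10})
\]
in $L^2L^2_-$. By \eqref{kernel}, the commutator has norm $O(h^3/b)=O(h^2)$. Proposition \ref{decay} and \eqref{Gest} now bound $\eps$ in $L^2(J_j;L^2_-)$. Use this bound for $j-1$ and $j$ in Duhamel's formula on $J_{j-1}\cup J_j$, and apply Lemma \ref{free}. We get
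\begin{equation}\label{rec}
X_j\lessapprox\sum_{k=j-3}^j\big(W_k+\Theta_k+h^{2/3}X_k\big)+s_j^{-10}.
\end{equation}
By iteration,
\begin{equation}\label{rec2}
X_j\lessapprox\sum_{k\le j}2^{k-j}(W_k+\Theta_k)+s_j^{-10}.
\end{equation}
Thus $X_j\lessapprox h^\sigma$ for all $j$, and $X_j\lessapprox h^{3/2}$ for $j\le10$. Lemma \ref{mod} and \eqref{init} give $|\eps|_w\lessapprox h^\sigma$. From \eqref{m} and \eqref{lam} we get $|\nu|\lesssim h^{7/6}$.

\step{Step 2: $b$ follows the mean of $\beta$}
Let $j>10$, let $J=J_{j-5}\cup\dots\cup J_j$, and let $\bar\beta$ be the mean of $\beta$ over a complete window in $J$. Since $3\sigma>2$, the estimate \eqref{means} gives
\begin{equation}\label{weak}
\int_I(\beta-\bar\beta)=o(h)\qquad\text{for }I\subset J,\ |I|\le1/h.
\end{equation}
So $b_s=\bar\beta-b^2+r$, where $\int_Ir=o(h)$ for all such $I$. Averaging over the window shows that $\bar\beta\sim b^2$ on $J$.

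The function $D=b-\sqrt{\bar\beta}$ solves $D_s=-(b+\sqrt{\bar\beta})D+r$, with a damping coefficient at least $h$. Apply Duhamel's formula, and the second mean value theorem on intervals of length $1/h$. This gives
\begin{equation}\label{bbeta}
b=\sqrt{\bar\beta}+o(h)\qquad\text{on }J_{j-4}\cup\dots\cup J_j.
\end{equation}
On the windows $j\le10$, \eqref{mint} gives $\beta=\beta(s_0)+o(h^2)$. The same argument with $\bar\beta=\beta(s_0)$ then proves \eqref{bbeta} on these windows, because $D(s_0)=o(h)$. In particular, $b$ varies by $o(h)$ on any five consecutive windows. By \eqref{mint},
\begin{equation}\label{betapt}
\beta=(1+o(1))b^2+O(X_j^2+X_{j-1}^2)\qquad\text{on }J_j.
\end{equation}

If $X_j+X_{j-1}\le h^2$, then \eqref{betapt} gives $\Theta_j\le\theta_j$, where $\theta_j$ has the form
\[
\theta_j=e^{-(1-o(1))\pi/(2b(s_j))}.
\]
Here powers of $h$ are absorbed in the exponent, as $b\le h^{1/2}$. Otherwise $\Theta_j\le h^{98}(X_j+X_{j-1})$. Inserting this in \eqref{rec}, we see that \eqref{rec2} holds with $\theta_k$ in place of $\Theta_k$. Hence, for $p=2,4$, and summing over the windows which meet an interval $[s,s']$ with $s'\le s^2$,
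\begin{equation}\label{lp}
\sum_jX_j^p\lessapprox h(s)^{p\sigma}+\sum_j\theta_j^p.
\end{equation}

\step{Step 3: the lower bound for $b$}
Fix $0<\eta\le\frac12$, and let $s$ be large depending on $\eta$. Suppose that $b\le(\pi-\eta)h$ on $[s,s']$, with $s'\le s^2$. Then $\theta_j^2\le s_j^{-1-\eta/4}$ there. By \eqref{lp}, both $X$ and $\bar\Theta$ are $\lessapprox h^\sigma$ on the whole of $[s,s']$. So \eqref{means} and \eqref{bbeta} give
\[
b(s')=(1+o(1))b(s).
\]
Recall that $h(s^2)=h(s)/2$. It follows that $b/h$ cannot descend from $\pi-\eta$ to $\pi-2\eta$, and cannot stay below $\pi-\eta$ forever. Taking $\eta=\frac12$ gives $b\ge2h$. If the assumptions hold for all $s^*$, we also get
\begin{equation}\label{liminf}
\liminf_{s\to\infty}b/h\ge\pi.
\end{equation}

\step{Step 4: almost monotonicity of $\beta$}
Let $s\in J_j$, $s'\ge s$ and $\cE=\cE([s,s'])$. Conservation of mass gives
\[
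\|P_{\beta(s')}\|_2^2-\|P_{\beta(s)}\|_2^2=-\|\cE\|_2^2-2\big(e^{-it\Delta}g\eps(s),\cE\big).
\]
By Duhamel's formula and $(H_\sigma)$, we split $\eps(s)$ into four parts.

The evolution of $e^\sharp$, and the wave emitted in $J_{j-1}\cup J_j$, have $L^2$ norms $\lessapprox h^\sigma$. They contribute at most $\frac12\|\cE\|_2^2+C|\log h|^Ch^{2\sigma}$. The other two parts are the evolution of $e^\flat$ and the older emitted waves. We pair them with $G$ window by window, using $\|G\|_{\cN(J_k)}\lessapprox h_k^\sigma$. By $(H_\sigma)$ and \eqref{old}, they contribute $\lessapprox h^{2\sigma}$. Since $\frac d{d\beta}\|P_\beta\|_2^2$ is close to $2d_0>0$, we conclude that
\begin{equation}\label{mono}
\beta(s')\le\beta(s)+C|\log h|^Ch(s)^{2\sigma},\qquad\|\cE([s,s'])\|_2^2\lesssim h(s).
\end{equation}

\step{Step 5: the upper bound for $b$}
Let $[S,2S]\subset[s_0,s^*]$. By Lemma \ref{flux}, Bessel's inequality for the almost orthogonal family $\psi_j$, and \eqref{mono},
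\[
\sum_{J_j\subset[S,2S]}e^{-(1+C\eta)\pi/b(s_j)}\lesssim1+|\log h|^C\sum_jX_j^4.
\]
By \eqref{lp}, the last term is at most $1$ plus a small multiple of the left side. So the left side is bounded. After renaming $\eta$, we find that for each small $\eta$ and all large $S$,
\begin{equation}\label{good}
b\le(1+4\eta)\pi h\quad\text{on all but $O(S^{1-\eta})$ of the windows in }[S,2S].
\end{equation}
There are about $Sh^3$ windows in $[S,2S]$. So for $s\ge4s_0$, \eqref{good} and \eqref{bbeta} provide a time in $[s/4,s/2]$ at which $\beta\le(\pi+o(1))^2h^2$. For $s\le4s_0$, the time $s_0$ has this property. Now \eqref{mono} and \eqref{bbeta} give the stated upper bound for $b(s)$. The bound for $|\beta|$ follows from \eqref{betapt}. This proves Lemma \ref{boot}. \qed

\subsection{The log-log law}\label{sslaw}
Suppose that \eqref{init} holds, and that $(H_\sigma)$ holds on every interval on which \eqref{B} does. By Lemma \ref{boot} and continuity, \eqref{B} holds for all $s\ge s_0$. By \eqref{lam}, the time $T=t(\infty)$ is finite, $z$ converges, and
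\[
T-t=(1+o(1))\frac{\la^2}{2b}.
\]
By \eqref{mono}, $e^{-it\Delta}g\eps$ converges in $L^2$. As $b,\beta,\nu\to0$, we obtain \eqref{profile}.

By \eqref{liminf} and \eqref{good}, $b/h\to\pi$ outside a set of density zero, for $ds$ and hence also for $dt/(T-t)=(2+o(1))b\,ds$. Moreover $\int^sb=(\pi+o(1))s/\log s$. So
\[
|\log(T-t)|=(2\pi+o(1))\frac s{\log s},\qquad\log|\log(T-t)|=(1+o(1))\log s.
\]
This gives \eqref{law} outside a set of density zero. It also gives \eqref{intlaw}, because $\|u\|_{L^4_{t,x}}^4=(1+o(1))\|Q\|_4^4\,s$ and $\|Q\|_4^4=2\|Q\|_2^2$. If $\sigma>1$, then $b/h\to\pi$ by Lemma \ref{boot} and \eqref{liminf}, and the pointwise law holds.

\subsection{Proof of Theorem \ref{prepthm}}
Normalize $(\la_0,z_0,\gamma_0)=(1,0,0)$. Averaging $\ip{e^{it\Delta}r}\phi$ and its time derivative over $[0,1]$ gives $|\ip r\phi|\lesssim\|r\|_Z\|\phi\|_{W^{2,4/3}}$. So we can impose \eqref{orth} by changing $(g_0,b_0^2)$ by $O(b_0^{10})$. This changes $r$ by $O(b_0^{10})$ in $H^1$, and hence in $Z$.

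Define $s_0$ by $b(s_0)=\pi h(s_0)$. Then \eqref{init} holds. Under \eqref{B}, the estimates \eqref{lam} and \eqref{Zest} give $\sum_{k\ge j}W_k\le h_j^2$. Thus $(H_{3/2})$ holds with $e^\sharp=0$, and Section \ref{sslaw} applies. The statement on random data follows from Lemma \ref{random}. \qed

\subsection{Proof of Theorem \ref{main}(i) and Corollary \ref{cor}}\label{ssmain}
We may assume $\sigma\le3/2$, and we take $\sigma=3/2$ if $f_1=0$. Let $U$ be the solution with data $u_0$. Fix $t_0$ as in \eqref{MRdata}, with $\la_0\le1$ and $b_0$ small depending on $\sigma$. Constants may now depend on $U$ and $t_0$. For $f=f_1+f_2$ small in $L^2$, the stability theory gives
\[
u(t_0)=U(t_0)+e^{it_0\Delta}f+d,\qquad d=i\int_0^{t_0}e^{i(t_0-t)\Delta}(|u|^2u-|U|^2U)\,dt,
\]
where the nonlinear difference has norm $O(\|f\|_2)$ in $L^{4/3}_{t,x}$. By the Strichartz and dispersive estimates,
\begin{equation}\label{d}
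\|d\|_2+\|e^{it\Delta}d\|_{L^8(t\ge\la_0^2;L^4)}\lesssim\|f\|_2.
\end{equation}
For small $\delta$ we impose \eqref{orth} and obtain \eqref{init} as above. Then $g\eps(s_0)=r+e^{it_0\Delta}f+d$. The term $r$ contributes at most $h_j^2$ to $\sum_{k\ge j}W_k$, and we always place it in $e^\flat$.

If $s_j\le2s_0$, we place $e^{it_0\Delta}f+d$ in $e^\sharp$. If $s_j>2s_0$, then $\log\log(1/\la(s_j))\gtrsim\log s_j$ by \eqref{lam}. In this case we place in $e^\sharp$ only the frequencies of $f_1$ above $N=\la(s_j)^{-1/2}$, which have $L^2$ norm $O(\delta h_j^\sigma)$. The rest of $e^{it_0\Delta}f+d$ evolves with $L^8_tL^4_x$ norm $O(\delta N^{1/4})$ at the relevant times. By \eqref{Zest}, it contributes $O(\delta h_j^{-1}\la(s_j)^{1/8})$ to the sum in $(H_\sigma)$.

So $(H_\sigma)$ holds when $\delta$ is small, and Section \ref{sslaw} proves Theorem \ref{main}(i). Corollary \ref{cor} follows from the case $f_1=0$ and Lemma \ref{random}. \qed

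\section{Proof of instability}\label{s7}
We prove Theorem \ref{main}(ii) in $\cH^{\sigma_0}$, where $\sigma_0<2/3$. Fix $0<\kappa<\min(\frac1{100},\frac23-\sigma_0)$, and put $\sigma=\frac23+\frac\kappa{13}$. Choose $t_0$ as in Section \ref{ssmain}, so that Lemma \ref{boot} applies both with $\sigma$ and with $3/2$. In this section $o(1)$ refers to a parameter $\la_*\to0$.

\step{Step 1: the perturbation}
Set
\[
h_*=\frac1{\log\log(1/\la_*)},\qquad K=h_*^{-\kappa},\qquad\delta=h_*^{2/3}K^{5/12},\qquad\mu^2=\frac{\pi^2Q(0)}{8d_0}\,\frac{\delta^3}K.
\]
Then $\mu\sim h_*K^{1/8}$ and $\delta K^{-1/2}=h_*^{2/3+\kappa/12}$. Let $\Gamma(t,x)=(1+4it)^{-1}e^{-|x|^2/(1+4it)}$, which is a free wave. For $p=(t_1,x_1,\gamma_1)$, put $t_*=t_1+\la_*^2$ and
\[
w_p(t,x)=\delta e^{i\gamma_1}\frac K{\la_*}\,\Gamma\Big(\frac{K^2(t-t_*)}{\la_*^2},\frac{K(x-x_1)}{\la_*}\Big).
\]
We perturb $u_0$ by $f=w_p(0)$. Uniformly in $p$, we have $\|f\|_{\cH^{\sigma_0}}\lesssim\delta h_*^{-\sigma_0}\to0$.

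The beam satisfies $\|w_p\|_2\lesssim\delta$ and $\|w_p(t)\|_\infty\lesssim\delta\la_*/(K|t-t_*|)$. In any frame, and on any set of times,
\begin{equation}\label{beam}
\|g^{-1}w_p\|_{L^2_sL^2_-}\lesssim\|w_p\|_{L^2_tL^\infty_x},\qquad\|g^{-1}w_p\|_{L^4_{s,y}}\lesssim\delta^{1/2}\|w_p\|^{1/2}_{L^2_tL^\infty_x}.
\end{equation}
In particular, the $\cS$ norm of $g^{-1}w_p$ over $|t-t_*|\ge\la_*^2/2$ is $O(\delta K^{-1/2})$.

\step{Step 2: aiming the beam}
Let $t_1\ge t_0$, and decompose the solution from time $t_0$ on, as in Section \ref{ssmain}. Under \eqref{B}, the function
\[
\mathcal C(s)=\la(s_0)^{-1}+\int_{s_0}^s\frac b\la
\]
is strictly increasing, and equals $(1+O(h^{7/6}))/\la$ by \eqref{lam}. We follow the solution until $t=t_1$ or $\mathcal C=1/\la_*$, whichever comes first. Call this physical time $\tau_p$.

We check $(H_\sigma)$ up to $\tau_p$. The terms $r$ and $d$, and the case $s_j\le2s_0$, are treated as in Section \ref{ssmain}. We have $\la\gtrsim\la_*$, so $h\gtrsim h_*$ by \eqref{lam}. If $J_{j+1}$ is complete, then $t_*-t\gtrsim\la(s_{j+1})^2$ on $J_j$, while $\la_*\lesssim\la(s_{j+2})$. So \eqref{beam} gives $\|g^{-1}w_p\|_{\cS(J_j)}\le s_j^{-10}$. The last two windows contribute $O(\delta K^{-1/2})=o(h^\sigma)$. Hence $(H_\sigma)$ holds, and Lemma \ref{boot} shows that \eqref{B} persists up to $\tau_p$. Moreover, $(H_{3/2})$ holds once the last two windows are removed.

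The time $\tau_p$ depends continuously on $p$, and so does
\[
p\mapsto\Big(\tau_p+1-\la_*\mathcal C,\ z,\ \gamma+1+\frac\pi2\Big),
\]
where $\mathcal C$, $z$ and $\gamma$ are evaluated at time $\tau_p$. By \eqref{lam} and \eqref{m}, this map takes values in a box in $[t_0,\infty)\times\R^2\times\R$ which is independent of $p$. By Brouwer's theorem it has a fixed point, which we use from now on.

At the fixed point, both $\tau_p=t_1$ and $\mathcal C=1/\la_*$ hold, since either of them implies the other. Let $s_*$ be the corresponding rescaled time. Then
\[
\la(s_*)=(1+o(1))\la_*,\qquad z(s_*)=x_1,\qquad\gamma_1=\gamma(s_*)+1+\frac\pi2.
\]
Also $h(s_*)=(1+o(1))h_*$ by \eqref{lam}. Below we write $h=h_*$.

\step{Step 3: the state before the collision}
Apply Lemma \ref{boot} with exponent $3/2$ up to the last two windows, and use the slow variation of $b$ across them. This gives $b(s_*)\lesssim h$. By \eqref{weak} and \eqref{bbeta},
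\begin{equation}\label{pre}
\beta_{I'}=O(h^2)=o(\mu^2),\qquad I'=[s_*-1/h,\,s_*].
\end{equation}
By \eqref{rec2}, $X_j\lessapprox\delta K^{-1/2}$ on the last three windows. So by Duhamel's formula, \eqref{old0} and \eqref{d}, we can write $g\eps(s_*)=w_p(t_1)+e'+e''$ with
\begin{equation}\label{split}
\|e'\|_2\lessapprox\delta K^{-1/2},\qquad\|e^{it\Delta}e''\|_{L^8(t\ge0;L^4)}\le s_*^{-20}\la_*^{-1/4}.
\end{equation}

\step{Step 4: the radiation during and after the collision}
We continue the decomposition to an interval $[s_*,s^\dagger]$, with $s^\dagger\le s_*+2/\mu$, on which $b\ge-1$ and
\begin{equation}\label{B2}
|\beta|\le h,\quad|\eps|_w\le h^{1/2},\quad\|\eps\|_{\cS}\le h^{3/5},\quad\Big|\int_I\beta\Big|\le\frac\mu2\ \text{ for }|I|\le\frac1{4\mu}.
\end{equation}
We will improve each bound in \eqref{B2}. By \eqref{mint}, $\int|m|\lesssim h^{11/10}=o(\mu)$. The equation for $b$ then gives $b\lesssim\mu$ and $\int b^2\le2$. So $\int|b|\le2\mu^{-1/2}$ and $\la_*\lesssim\la\le s_*\la_*$. By H\"older's inequality and \eqref{split}, the evolution of $e''$ has $\cS$ norm at most $s_*^{-10}$.

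On $[s_*,s_*+2]$ we have $\la=(1+o(1))\la_*$. The function $w=g^{-1}w_p$ satisfies there
\begin{equation}\label{wbd}
\|w\|_2\lesssim\delta,\qquad\|w\|_\infty\lesssim\frac{\delta\la_*^2}{K|t-t_*|}.
\end{equation}
With \eqref{beam}, this gives $\|w\|_{L^2L^2_-}\lesssim\delta K^{-1/2}$ on $[s_*,s^\dagger]$. Also $\|w\|_{L^4_{s,y}}\lesssim\delta$.

The frame need not be $\mu$-regular, since $|b|$ may become large. But $\cU$ depends only on $(\beta,m)$. Divide $[s_*,s^\dagger]$ into at most eight intervals of length at most $1/(4\mu)$. On each of them, solve \eqref{m} with the same $(\beta,m)$, starting from $b=\nu=0$. By \eqref{B2}, the new parameter $b$ stays in $[-\mu,\mu]$, and the new frame is $\mu$-regular. So Lemma \ref{free} and Proposition \ref{decay} hold on each interval.

On the first interval, Duhamel's formula and \eqref{Gest} now give
\[
Y\lessapprox\delta K^{-1/2}+h^{3/5}X,\qquad X\lessapprox\delta+Y+h^{3/5}X.
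\]
Hence $X\lessapprox\delta$, and $Y+\|G\|_\cN\lessapprox\delta K^{-1/2}$. The wave emitted on this interval obeys the same bound as $e'$, so the argument repeats on the next one. On $J=I'\cup[s_*,s^\dagger]$ we obtain
\begin{equation}\label{post}
X\lessapprox\delta,\qquad Y+\|\eps-w\|_{\cS(J)}\lessapprox\delta K^{-1/2}.
\end{equation}
With Lemma \ref{mod}, this improves the first three bounds in \eqref{B2}.

\step{Step 5: the loss of mass}
Let $I\subset[s_*+2,s^\dagger]$. Apply Lemma \ref{nf} with $\chi'=\mathbf 1_{I'}/|I'|-\mathbf 1_I/|I|$. By \eqref{post}, the error terms other than $Y^2/|I|$ are
\[
\lessapprox\delta^3K^{-5/4}+\delta^4+h^{3/4}\delta^2,
\]
which is $o(\mu^2)$. Outside $[s_*,s_*+2]$ we have $\|\eps\|_\cS\lessapprox\delta K^{-1/2}$, so this region contributes $o(\mu^2)$ to the cubic integral. On $[s_*,s_*+2]$, \eqref{wbd} gives $\|Q^{1/2}w\|^2_{L^{8/3}_{s,y}}\lesssim\delta^2K^{-3/4}$. So replacing $\eps$ by $w$ there costs
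\[
\lesssim\|Q^{1/2}w\|^2_{L^{8/3}}\|\eps-w\|_{L^4}+\|\eps-w\|_\cS^3\lessapprox\delta^3K^{-5/4}.
\]

It remains to compute the cubic integral of $w$. Rescale so that $\la_*=1$. Then
\[
\int_{s_*}^{s_*+2}\!\!\int Q|w|^2w=\frac{\delta^3e^{i\gamma_1}}K\iint|\Gamma|^2\Gamma(\tau,x)\,\overline{gQ}\Big(t_*+\frac\tau{K^2},\,x_1+\frac xK\Big)\,dx\,d\tau,
\]
where the range of $\tau$ exhausts $\R$. The function $|\Gamma|^2\Gamma$ is a complex Gaussian in $x$, so its Fourier transform is largest in modulus at the origin, and
\[
\int|\Gamma|^2\Gamma\,dx=\frac\pi{(1+4i\tau)(3-4i\tau)}.
\]
The Fourier transform of $gQ$ is bounded in $L^1$, and this norm is invariant under dilations. So the inner integral is $O(\langle\tau\rangle^{-2})$. The last factor of the integrand equals $e^{-i(\gamma(s_*)+1)}Q(0)+o(1)$, locally uniformly. Finally,
\[
\int_\R\frac{\pi\,d\tau}{(1+4i\tau)(3-4i\tau)}=\frac{\pi^2}8.
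\]
By dominated convergence and the choice of $\gamma_1$, the cubic integral equals $(i+o(1))d_0\mu^2$.

Lemma \ref{nf} and \eqref{pre} thus give $\beta_I=-(1+o(1))\mu^2+O(Y^2/|I|)$. Since $Y^2=o(\mu)$, and $|\beta|\le h=o(\mu)$ on $[s_*,s_*+2]$, we conclude that
\begin{equation}\label{neg}
\int_I\beta=-\mu^2|I|+o(\mu)\qquad\text{for every interval }I\subset[s_*,s^\dagger].
\end{equation}
This improves the last bound in \eqref{B2}. So the decomposition continues until $b=-1$ or $s=s_*+2/\mu$.

\step{Step 6: scattering}
Let $r=\mu(s-s_*)$ and $x=-b/\mu$. By \eqref{m} and \eqref{neg},
\[
x=\xi+o(1),\qquad\xi(r):=r+\int_0^rx^2.
\]
Thus $\xi'\ge0.9(1+\xi^2)$, and $\xi$ cannot remain finite on $[0,2]$. Therefore $b$ reaches $-1$.

At that time, up to the symmetries of \eqref{nls}, the solution equals $e^{i|y|^2/4}(P_\beta+\eps)$. Here $\beta=o(1)$, and by conservation of mass
\[
\|\eps\|_2^2=\|u_0+f\|_2^2-\|P_\beta\|_2^2\le\alpha^*+o(1).
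\]
The solution with data $e^{i|y|^2/4}Q$ is $gQ$, where $\beta=0$, $m=0$ and $\la=1+t$. It has finite $L^4$ norm on $[0,\infty)\times\R^2$. If the universal constant $\alpha^*$ is small, the stability theory shows that $u$ also has finite $L^4$ norm on $[0,\infty)\times\R^2$. So $u$ is global forward in time and scatters. Letting $\la_*\to0$ completes the proof of Theorem \ref{main}. \qed

\end{document}
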